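\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ker}{\mathcal K}
\newcommand{\Res}{\mathcal R}
\newcommand{\WP}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Multiplier theorem for contact manifolds]{A sharp multiplier theorem for contact manifolds: from the topological to the homogeneous dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a compact contact manifold of topological dimension $d$ and homogeneous dimension $Q$. Between the Riemannian and the Carnot--Carath\'eodory distance lies a family of distances whose Hausdorff dimensions $\nu$ fill the interval $[d,Q]$. We prove that, if the coefficients of $L$ are Lipschitz for the distance of dimension $\nu$, then $F(L)$ is of weak type $(1,1)$ and bounded on $L^p$, $1<p<\infty$, whenever $F$ satisfies H\"ormander's condition of order $s>\nu/2$. This threshold is sharp, for every $\nu$ and on every such manifold. In particular, half the topological dimension suffices for Lipschitz coefficients, but not for H\"older coefficients of any exponent less than one, while for Carnot--Carath\'eodory Lipschitz coefficients half the homogeneous dimension is needed. The positive result rests on a weighted Plancherel estimate, proved without symmetries or parametrices. The examples are built by a resonant transfer of waves between Landau levels.
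\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $d=2n+1$ with a smooth contact form $\theta$. Let $H=\ker\theta$, and let $Z$ be the Reeb vector field. We fix an auxiliary smooth Riemannian metric, with distance $\dist$. Its restriction to $H$ defines a horizontal gradient $\nabla$ and a Carnot--Carath\'eodory distance $\varrho$. The Hausdorff dimension of $(M,\varrho)$ is the homogeneous dimension $Q=2n+2$.

By a \emph{structure} on $M$ we mean a pair $(g,m)$, consisting of a continuous inner product on $H$ and a continuous positive density. Its sub-Laplacian $L$ is the self-adjoint operator on $L^2(M,m)$ associated with the form
\[
\mathcal E(u,v)=\int_M g^*(du|_H,d\bar v|_H)\,dm .
\]
We ask for which $s$ the Mihlin--H\"ormander estimate
\begin{equation}\label{eq:mh}
\|F(L)\|_{L^p\to L^p}\lesssim_{p,s}\|F\|_{(s)}:=|F(0)|+\sup_{t>0}\|F(t\,\cdot)\chi\|_{L^2_s(\RR)}
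\end{equation}
holds for all $p\in(1,\infty)$. Here $L^q_s$ denotes the $L^q$ Sobolev space of order $s$, and $0\ne\chi\in C_c^\infty(0,\infty)$. The general theory provides the following information.

\begin{thm}[\cite{DOS,He95,MMNG}]\label{thm:known}
If $L^2_s$ is replaced by $L^\infty_s$, then \eqref{eq:mh} holds for every structure, all $p\in(1,\infty)$ and all $s>Q/2$. If the structure is smooth and \eqref{eq:mh} holds for all $p\in(1,\infty)$, then $s\ge d/2$.
\end{thm}

The gap between $d$ and $Q$ has been studied mainly on groups. On stratified groups $s>Q/2$ suffices \cite{Ch,MaMe}, and Hebisch \cite{He93} and M\"uller and Stein \cite{MuSt} discovered that on Heisenberg groups $s>d/2$ does. The same improvement holds on complex spheres \cite{CKS,CS} and, by the work of Martini and Plewa \cite{MP}, on solvable extensions of Heisenberg and M\'etivier groups. On $2$-step groups the threshold is always less than $Q/2$ \cite{MM}, but Yang \cite{Y} has recently shown that it can exceed $d/2$. Coefficients of limited regularity were treated by Dall'Ara and Martini \cite{DM} for Grushin operators, which remain translation-invariant in the degenerate directions.

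We show that on contact manifolds the relevant dimension is decided by the regularity of the coefficients. For $1/2\le\beta\le1$, let $\Lambda_\beta$ be the space of functions that are Lipschitz for $\varrho$ and $\beta$-H\"older for $\dist$. This is the Lipschitz space of the largest distance $\varrho_\beta$ dominated by both $\varrho$ and $\dist^\beta$. Up to equivalence, $\varrho_1=\dist$ and $\varrho_{1/2}=\varrho$. A small $\varrho_\beta$-ball of radius $r$ has size $r$ along $H$ and $r^{1/\beta}$ across it, so $(M,\varrho_\beta)$ has Hausdorff dimension
\[
\nu=2n+1/\beta\in[d,Q].
\]
A structure is \emph{of class $\Lambda_\beta$} if its coefficients in smooth frames are.

\begin{thm}\label{thm:main}
Let $1/2\le\beta\le1$, and let $L$ be the sub-Laplacian of a structure of class $\Lambda_\beta$. If $s>\nu/2$ and $\|F\|_{(s)}<\infty$, then $F(L)$ is of weak type $(1,1)$, and \eqref{eq:mh} holds for all $p\in(1,\infty)$. Moreover, the Bochner--Riesz means $(1-tL)_+^\kappa$, $t>0$, are uniformly bounded on $L^1(M)$ for $\kappa>(\nu-1)/2$.
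\end{thm}

As usual, $F$ is taken to be continuous on $(0,\infty)$. For $\beta=1$ the condition on $s$ is sharp by Theorem \ref{thm:known}. Our second result shows that it is sharp for all other $\beta$ as well.

\begin{thm}\label{thm:sharp}
Let $1/2\le\beta<1$. Every compact contact manifold $M$ carries a structure of class $\Lambda_\beta$, smooth outside one point, for which \eqref{eq:mh} fails whenever $1<p\le2$ and $s<\nu/2-Q(1-1/p)$. In particular, the corresponding weak type $(1,1)$ estimate fails for all $s<\nu/2$. Moreover, the Bochner--Riesz means of order $\kappa<(\nu-1)/2$ are not uniformly bounded on $L^1(M)$.
\end{thm}

Thus every number in $[d/2,Q/2]$ is the exact threshold of a sub-Laplacian on $M$, for instance on the $3$-sphere. This happens although all the tangent groups are Heisenberg groups, whose threshold is $d/2$. Lipschitz continuity is exactly the regularity, in the H\"older scale, that the theorem with half the topological dimension requires. At the other end, the value $Q/2$, which is never attained on a $2$-step group, is attained as soon as the coefficients are merely Lipschitz in the intrinsic sense.

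\subsection*{Proof strategy}
Consider a wave of frequency $\lambda$ for $\sqrt L$ and frequency $\mu\in[\lambda,\lambda^2]$ for $Z$. On the Heisenberg group, $\mu$ and the right-invariant momenta are conserved, and this confines the wave to a vertical tube of radius $\lambda/\mu$. This is the mechanism behind the weighted Plancherel estimates of \cite{He93,MP}.

On $M$ we replace translations by the flows of arbitrary contact vector fields. In time $\sigma$ such a flow changes the coefficients by $O(\sigma^\beta)$. Consequently, for a multiplier oscillating at scale $1/R$, the momenta are conserved up to $R^{1/\beta}$, which leads to the exponent $\nu$. To obtain $L^2$ rather than $L^\infty$ Sobolev norms, we need a spectral cluster estimate that is sensitive to $\mu$. We prove it by averaging quasimodes over dilations, in the spirit of Mourre's method \cite{Mou}.

For Theorem \ref{thm:sharp} we show that waves with $\mu\approx\lambda^{1/\beta}$ can indeed be freed. The interference pattern of two beams, used as a perturbation of the density, turns the narrower beam into the wider one with almost no loss. The idea comes from the coupled-wave theory of holograms \cite{Ko}. A fourth moment estimate makes the pattern bounded, and a lattice point count rules out unwanted resonances. After finitely many conversions the wave fills a set of almost unit volume. Perturbations at different frequencies are then added, as in the low regularity examples of \cite{KST,SS}.

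\subsection*{Structure of the paper}
Section \ref{s:prelim} fixes coordinates and recalls general kernel bounds. Section \ref{s:cluster} contains the cluster estimate, and Section \ref{s:mult} the proof of Theorem \ref{thm:main}. The conversion of beams is carried out in Section \ref{s:beams} and applied to Theorem \ref{thm:sharp} in Section \ref{s:sharp}.

\subsection*{Some remarks and open questions}
Our examples concern H\"ormander's $L^2$ condition, which is the one used in \cite{MP}. We do not determine the optimal $L^\infty$ Sobolev condition for $\beta<1$. Corank one is also essential to our summation over $\mu$, and the corresponding problem for manifolds modelled on general M\'etivier groups is left open.

\subsection*{Notation}
The symbols $\lesssim$ and $\simeq$ denote inequality and equivalence up to constants, which may depend on the structure and on the small exponent $\varepsilon>0$. Unlabelled norms are Hilbert space norms, and $\langle x\rangle=1+|x|$.

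\section{Contact manifolds and their sub-Laplacians}\label{s:prelim}

\subsection{Darboux charts}
Let $\HH^n=\RR^{2n}\times\RR$, with product
\[
(x,z)(x',z')=(x+x',\,z+z'+\omega(x,x')/2),
\]
where $\omega$ is the standard symplectic form, and with dilations $\delta_t(x,z)=(tx,t^2z)$. Put $x^j=\omega(x,e_j)$ and $Z=\partial_z$. The left- and right-invariant horizontal fields are $X_j=\partial_j+x^jZ/2$ and $\tilde X_j=\partial_j-x^jZ/2$, so that
\begin{equation}\label{eq:lr}
X_j-\tilde X_j=x^jZ .
\end{equation}
We write $W^1,W^2$ for the $L^2$ Sobolev spaces built on the $X_j$, and $W^{-1}$ for the dual of $W^1$. Convolution is given by $k*h(p)=\int k(q)h(q^{-1}p)\,dq$.

By Darboux's theorem, each $y\in M$ is the origin of a chart in $\HH^n$ in which $H$ is spanned by the $X_j$ and the Reeb field is $\partial_z$. Composing a finite atlas with left translations, we make these charts uniform in $y$. In such a chart
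\[
L=-m^{-1}\sum_{i,j}X_ia_{ij}X_j,
\]
where $a=(a_{ij})$ is real, symmetric and positive definite. The structure is of class $\Lambda_\beta$ precisely when, for $q=(x,z)$,
\begin{equation}\label{eq:class}
|a(pq)-a(p)|+|m(pq)-m(p)|\lesssim|x|+|z|^\beta .
\end{equation}

\subsection{Kernel bounds}
We denote integral kernels with respect to $m$ by $\Ker$. The doubling and Poincar\'e inequalities hold for smooth structures \cite{Je}, and hence for all structures. So the heat kernel satisfies Gaussian bounds and is H\"older continuous \cite{St}. In particular, for some $\gamma>0$,
\[
\|\Ker_{e^{-L/\lambda^2}}(\cdot,y)-\Ker_{e^{-L/\lambda^2}}(\cdot,y')\|_1\lesssim(\lambda\varrho(y,y'))^\gamma .
\]
By \cite[Lemma 4.3]{DOS} (see also \cite[Proposition 11]{MS}), if $\supp F\subseteq[-8,8]$, then for all integers $N\ge0$
\begin{equation}\label{eq:crude}
\sup_{y,\lambda}\int_M|\Ker_{F(L/\lambda^2)}(p,y)|\,(1+\lambda\varrho(p,y))^N\,dm(p)\lesssim_N\|F\|_{C^{N+Q}} .
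\end{equation}
If $\supp F\subseteq[1/4,4]$, write $F(t)=F(t)\tilde\chi(t)e^{-t}$ with a fixed $\tilde\chi\in C_c^\infty(-8,8)$. The last two bounds then give
\begin{equation}\label{eq:holder}
\|\Ker_{F(L/\lambda^2)}(\cdot,y)-\Ker_{F(L/\lambda^2)}(\cdot,y')\|_1\lesssim(\lambda\varrho(y,y'))^\gamma\,\|F(L/\lambda^2)\|_{1\to1}.
\end{equation}

\section{Spectral cluster estimates}\label{s:cluster}

\subsection{Quasimodes on the Heisenberg group}
We first work at unit frequency. Let $a$ and $m$ be bounded and uniformly positive on $\HH^n$, and suppose that they satisfy the rescaled form of \eqref{eq:class}:
\begin{equation}\label{eq:resc}
|a(pq)-a(p)|+|m(pq)-m(p)|\lesssim|x|/\lambda+(|z|/\lambda^2)^\beta,\qquad q=(x,z).
\end{equation}
For $E\simeq1$, $r\ge1$ and $\tau>0$ set
\[
P_E=-\sum X_ia_{ij}X_j-Em,\qquad \|w\|_{[\tau]}=\|w\|_{W^1}+\tau^{-1}\|P_Ew\|_{W^{-1}},
\]
\[
\eta_r=1/\lambda+(r/\lambda^2)^\beta,\qquad \mathcal B=\{|x|\le1/\tau,\ |z|\le r/\tau\}.
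\]
We also write $w_\sigma=w\circ\delta_{e^\sigma}$.

\begin{lm}\label{lm:dil}
For every $\varepsilon\in(0,1/2)$ there is an $N$ with the following property. If $N\eta_r\le\tau\le1$, then there is a probability measure $\pi$ on $[0,2]$ such that, for all $w$ supported in $\mathcal B$,
\[
\Big\|\int w_\sigma\,d\pi(\sigma)\Big\|_2\lesssim\tau^{1/2-\varepsilon}\|w\|_{[\tau]} .
\]
\end{lm}

\begin{proof}
In the following step all constants are independent of $N$. Let $\tau\le\tau'\le1/N$ and $\|w\|_{[\tau']}\le1$, and let $0\le\sigma\le N\tau'$. Then $w_\sigma$ is supported in $\mathcal B$. Since
\[
\delta_{e^\sigma}(x,z)=(x,z)\cdot((e^\sigma-1)x,(e^{2\sigma}-1)z),
\]
composition with $\delta_{e^\sigma}$ changes the coefficients on $\mathcal B$ by $O((1+\sigma/\tau)\eta_r)=O(\tau')$. Hence
\[
\|P_{e^{2\sigma}E}\,w_\sigma\|_{W^{-1}}\lesssim\tau'.
\]
By symmetry of the operator, it follows that
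\[
\Big|\int m\,w_\sigma\bar w_{\sigma'}\Big|\lesssim(1+|\sigma-\sigma'|/\tau')^{-1}.
\]
So, for any function $c$ with $|c|\le1$, the mean of $c(\sigma)w_\sigma$ over $[0,N\tau']$ has $L^2$ norm $O(\sqrt{\log N/N})$.

Let $\tilde w$ be the mean of $w_\sigma$. From $P_E=P_{e^{2\sigma}E}+(e^{2\sigma}-1)Em$ we get
\[
\|P_E\tilde w\|_{W^{-1}}\lesssim\tau'+N\tau'\sqrt{\log N/N}.
\]
Moreover $\|\tilde w\|_{W^1}\lesssim\|\tilde w\|_2+\|P_E\tilde w\|_{W^{-1}}$. Therefore
\[
\|\tilde w\|_{[N\tau']}\le C\sqrt{\log N/N}\le N^{\varepsilon-1/2}
\]
if $N$ is large. We iterate this with $\tau'=\tau,N\tau,\dots$ as long as $N\tau'\le1$. The dilation parameters add up to at most $2$.
\end{proof}

\begin{lm}\label{lm:point}
Let $k(x,z)=r^{-1}G(x,z/r)$, where $G$ ranges in a bounded subset of $C_c^\infty(\HH^n)$, and let $\tau\gtrsim\eta_r$. Assume either that $r\tau\ge1$, or that $\int G(x,z)\,dz=0$ for all $x$. If $\|\varphi\|_{W^2}+\tau^{-1}\|P_E\varphi\|_2\lesssim1$, then
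\[
|k*\varphi(0)|\lesssim r^{-1/2}\tau^{1/2-\varepsilon}.
\]
\end{lm}

\begin{proof}
For $\tau\gtrsim1$ this is the Cauchy--Schwarz inequality. So, after multiplying $\tau$ by a constant, we may assume that $N\eta_r\le\tau\le1$. Let $c$ be one of the coefficients $a_{ij},m$. We claim that
\begin{equation}\label{eq:two}
\|\langle x/r\rangle\,k*h\|_{L^2(\mathcal B)}\lesssim\|h\|_{W^1},\qquad
\|[c,k*]h\|_{L^2(\mathcal B)}\lesssim\eta_r\|h\|_{W^1}.
\end{equation}

If $p=(x,z)$ and $q\in\supp k$, then $q^{-1}p=p\cdot(O(1),O(r+|x|))$. Thus \eqref{eq:resc} gives
\begin{equation}\label{eq:wcomm}
\|\langle x/r\rangle^{-1}[c,k*]h\|_2\lesssim\eta_r\|h\|_2 .
\end{equation}
When $r\tau\ge1$ the weight is bounded on $\mathcal B$, and \eqref{eq:two} follows. In the other case $k=rZk_1$, where $k_1$ and $k_2=\tilde X_jk_1$ have the same form as $k$. By \eqref{eq:lr},
\begin{align*}
(x^j/r)\,k*h&=k_1*X_jh-k_2*h,\\
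(x^j/r)\,[c,k*]h&=[c,k_1*]X_jh-k_1*((X_jc)h)-[c,k_2*]h .
\end{align*}
The first identity gives the first bound in \eqref{eq:two}. The second, divided by $\langle x/r\rangle$, gives the other, in view of \eqref{eq:wcomm} and $|X_jc|\lesssim1/\lambda$.

Let $\chi(x,z)=\chi_0(\tau x,\tau z/r)$ be a cutoff supported in $\mathcal B$, with $\chi_0=1$ near $0$. Then $|\nabla\chi|\lesssim\min\{1,\tau\langle x/r\rangle\}$. Put $w=\chi\cdot(k*\varphi)$. Since $k*$ commutes with the $X_j$,
\[
P_E(k*\varphi)=k*P_E\varphi-\sum X_i[a_{ij},k*]X_j\varphi-E[m,k*]\varphi .
\]
The commutator of $P_E$ with $\chi$ contributes, in $W^{-1}$, at most a multiple of the $L^2$ norm of $|\nabla\chi|(|k*\varphi|+|k*\nabla\varphi|)$. So \eqref{eq:two} yields $\|w\|_{[\tau]}\lesssim1$.

Let $h(x,z)=r^{1/2}\int w_\sigma(x,rz)\,d\pi(\sigma)$, with $\pi$ as in Lemma \ref{lm:dil}. Then
\[
h(0)=r^{1/2}k*\varphi(0),\qquad\|h\|_2\lesssim\tau^{1/2-\varepsilon}.
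\]
On a fixed neighbourhood of $0$ every derivative of $h$ is $O(1)$, as one sees by differentiating $k$ and using the Cauchy--Schwarz inequality. Interpolation gives $|h(0)|\lesssim\tau^{1/2-2\varepsilon}$.
\end{proof}

\subsection{Clusters on the manifold}
Let $\lambda$ be large and $\lambda\le\mu\le\lambda^2$. A \emph{$\mu$-bump} at $y\in M$ is a function given in the chart at $y$ by
\[
b(x,z)=\lambda^{2n}\mu\,G(\lambda x,\mu z),
\]
with $G$ in a bounded subset of $C_c^\infty(\HH^n)$. Note that $\|b\|_2+\lambda^{-1}\|\nabla b\|_2\lesssim(\lambda^{2n}\mu)^{1/2}$.

\begin{prop}\label{prop:cluster}
Let $1/\lambda\le\tau\le1$, and let $b$ be a $\mu$-bump with $\mu\ge\tau^{-1/\beta}$. If $I$ is an interval of length $O(\tau)$ in a fixed compact subset of $(0,\infty)$, then
\[
\|\ind_I(L/\lambda^2)b\|_2\lesssim(\lambda^{2n}\mu)^{1/2}\tau^{1/2-\varepsilon}.
\]
\end{prop}

\begin{proof}
Let $E\in I$, and let $u$ be a unit vector in the range of $\ind_I(L/\lambda^2)$. We must bound $\int u\bar b\,dm$. As $m=m(0)+O(\tau)$ on $\supp b$, we may use Lebesgue measure instead.

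Take a cutoff $\chi$ equal to $1$ near $y$, with small fixed support. Extend the coefficients from a neighbourhood of $\supp\chi$ to $\HH^n$, keeping \eqref{eq:class} and keeping them uniformly close to their values at $0$. After rescaling, \eqref{eq:resc} holds, and $\varphi=\lambda^{-Q/2}(\chi u)\circ\delta_{1/\lambda}$ satisfies
\[
\|\varphi\|_{W^1}\lesssim1,\qquad\|P_E\varphi\|_2\lesssim\tau+1/\lambda\lesssim\tau .
\]
The operator $1-\sum a_{ij}(0)X_iX_j$ is an isomorphism $W^2\to L^2$ \cite{Fo}. So is its small perturbation $1-\sum X_ia_{ij}X_j$, which is moreover injective on $W^1$. Hence $\|\varphi\|_{W^2}\lesssim1$.

With $r=\lambda^2/\mu$ and $k_r(x,z)=r^{-1}\bar G(-x,-z/r)$, we have $\int u\bar b=\lambda^{Q/2}k_r*\varphi(0)$. Choose $J$ with $2^Jr\ge\lambda$, and write
\[
k_r=\sum_{0\le j<J}(k_{2^jr}-k_{2^{j+1}r})+k_{2^Jr}.
\]
Since $\eta_{2^jr}\lesssim2^j\tau$, Lemma \ref{lm:point} applies to the $j$th term, $0\le j\le J$, with parameters $2^jr$ and $2^j\tau$. It gives the summable bound $2^{-j\varepsilon}r^{-1/2}\tau^{1/2-\varepsilon}$. Finally, $\lambda^Q/r=\lambda^{2n}\mu$.
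\end{proof}

\section{The multiplier theorem}\label{s:mult}

\subsection{Commutators with contact flows}
Let $\mathcal H$ be the form domain of $L$, with inner product $\langle u,v\rangle_{L^2}+\lambda^{-2}\mathcal E(u,v)$. The operator $S=(1+L/\lambda^2)^{-1}$ is self-adjoint on $\mathcal H$, and $\langle Su,v\rangle_{\mathcal H}=\langle u,v\rangle_{L^2}$. In this section unlabelled norms refer to $\mathcal H$.

Every real $h\in C^\infty(M)$ determines a vector field $W_h$ whose flow preserves $H$ and such that $W_h-hZ$ is horizontal. In particular $W_1=Z$. Let $U_\sigma$ denote composition with this flow at time $\sigma$.

\begin{lm}\label{lm:flow}
For $|\sigma|\le1$ and $h$ in a bounded subset of $C^\infty(M)$, we have $\|U_\sigma\|\lesssim1$ and $\|[S,U_\sigma]\|\lesssim|\sigma|^\beta$, uniformly in $\lambda$.
\end{lm}

\begin{proof}
The flow is $O(|\sigma|)$-close to the identity in $C^1$. So it carries $(g,m)$ to a structure that is uniformly $O(|\sigma|^\beta)$-close to $(g,m)$. This means that
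\[
U_\sigma^*U_\sigma=1+O(|\sigma|^\beta),\qquad U_\sigma^*SU_\sigma=S+O(|\sigma|^\beta).
\]
Hence $U_\sigma^*[S,U_\sigma]=O(|\sigma|^\beta)$, and $U_\sigma^*$ has the bounded inverse $U_{-\sigma}^*$.
\end{proof}

Let $I_0=[1/10,9/10]$ and $R\ge1$. Partition $I_0$ into consecutive intervals $J_i$ of equal length $\simeq1/R$, and set
\[
\Pi_i=\ind_{J_i}(S),\qquad [u]=\|u\|+R^{1/2}\max_i\|\Pi_iu\| .
\]

\begin{lm}\label{lm:comm}
Suppose that $\supp f\subseteq[1/5,4/5]$ and $\|f^{(j)}\|_2\lesssim R^j$ for $j\le2$. Then, for every bounded operator $B$,
\[
\|f(S)u\|\lesssim[u],\qquad\|[f(S),B]u\|\lesssim R\log(2R)\,\|[S,B]\|\,[u].
\]
\end{lm}

\begin{proof}
Let $c_i^2=R\sum_{j\le2}R^{-2j}\|f^{(j)}\|^2_{L^2(5J_i)}$. Then $\sum c_i^2\lesssim R$ and $\sup_{J_i}|f|\lesssim c_i$, which gives the first bound.

Put $\eta=\|[S,B]\|$. We claim that
\begin{equation}\label{eq:block}
\|\Pi_j[f(S),B]\Pi_i\|\lesssim R\eta\,\frac{c_i+c_j}{1+|i-j|}.
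\end{equation}
If $j\ge i+2$, then
\[
\Pi_jB\Pi_i=\int_0^\infty e^{-tS}\Pi_j[S,B]\Pi_ie^{tS}\,dt
\]
has norm $O(R\eta/|i-j|)$, and \eqref{eq:block} follows. The case $i\ge j+2$ is symmetric. If $|i-j|\le1$, we multiply $f$ by a cutoff adapted to $5J_i$ and equal to $1$ on $3J_i$. We then use
\begin{equation}\label{eq:fourier}
\|[\phi(S),B]\|\lesssim\eta\int|t\hat\phi(t)|\,dt,
\end{equation}
which follows from $\|[e^{itS},B]\|\le|t|\eta$. For the localised $f$ the integral is $O(Rc_i)$, by the Cauchy--Schwarz inequality. This proves \eqref{eq:block}.

With $\Pi=\sum\Pi_i$, Young's inequality and \eqref{eq:block} give the required bound for $\Pi[f(S),B]\Pi u$. Finally, take $\phi\in C_c^\infty(I_0)$ equal to $1$ on $[1/5,4/5]$. Then
\[
[f(S),B](1-\Pi)=f(S)[\phi(S),B](1-\Pi)
\]
has norm $O(R^{1/2}\eta)$ by \eqref{eq:fourier}. The same holds for $(1-\Pi)[f(S),B]$.
\end{proof}

\subsection{Weighted Plancherel estimate}

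\begin{prop}\label{prop:wp}
Let $\lambda$ be large, $R\ge1$, $t=R/\lambda$ and $\mu_*=\lambda+R^{1/\beta}$. Suppose that $\supp F\subseteq[1/4,4]$ and $\|F^{(j)}\|_2\le R^j$ for $j\le2$. If $b$ is a $\lambda^2$-bump at $y$ and $0<\rho\lesssim\min\{1,R^2/\lambda\}$, then
\[
\int_{\dist(\cdot,y)\ge\rho}|F(L/\lambda^2)b|^2\,dm\lesssim R^\varepsilon\lambda^{2n}(1+t)\,\mu_*/\rho .
\]
\end{prop}

\begin{proof}
In this proof $\lesssim$ also hides factors $R^\varepsilon$. Write $F(L/\lambda^2)=f(S)$, with $f$ as in Lemma \ref{lm:comm}, and put $C_\mu=(\lambda^{2n}(1+t)\mu)^{1/2}$. Proposition \ref{prop:cluster}, with $\tau=\max\{1/R,1/\lambda\}$, shows that
\begin{equation}\label{eq:bump}
[b']\lesssim C_\mu\quad\text{for every $\mu$-bump $b'$ with $\mu\ge\min\{\mu_*,\lambda^2\}$}.
\end{equation}
Let $A_\mu$ be the average of the Reeb flow over times $\sigma/\mu$, against a fixed probability density in $\sigma$ belonging to $C_c^\infty(-1,1)$. We claim that, for such a bump $b'$ at $y$,
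\begin{equation}\label{eq:claim}
\|f(S)(1-A_\mu)b'\|_{L^2(\dist(\cdot,y)\ge\rho)}\lesssim\eta:=C_\mu\Big(\frac{\mu_*}{\rho\mu}\Big)^\beta\qquad\text{if }\rho\mu\ge\mu_* .
\end{equation}

Embed $M$ in a Euclidean space, and let $h$ run over the coordinate functions minus their values at $y$. Then $\max_h|h|\simeq\dist(\cdot,y)$, so we may work on a set $\{|h|\ge c\rho\}$. Since $h(y)=0$, the field $\lambda^{-1}W_h$, written in the variables $(\lambda x,\mu z)$, has coefficients bounded in $C^\infty_{\mathrm{loc}}$. Thus $\lambda^{-1}W_hb'$ is a $\mu$-bump.

Let $u=f(S)b'$ and $\sigma_0=1/(\rho\mu)$. For $0\le\sigma\le\sigma_0$ we have $R\sigma^\beta\le1$, so Lemmas \ref{lm:flow} and \ref{lm:comm} give $\|f(S)U_\sigma W_hb'\|\lesssim\lambda C_\mu$. Consequently
\[
\|U_\sigma u-u\|\le\|[U_\sigma,f(S)]b'\|+\|f(S)(U_\sigma b'-b')\|\lesssim(R\sigma^\beta+\lambda\sigma)C_\mu\lesssim\eta .
\]
The mean $u'$ of $U_\sigma u$ over $[0,\sigma_0]$ therefore satisfies
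\[
\|u-u'\|_2\lesssim\eta,\qquad\|W_hu'\|_2\lesssim\eta/\sigma_0,\qquad\|\nabla u'\|_2\lesssim\lambda C_\mu\lesssim\eta/\sigma_0 .
\]
Hence $\|hZu'\|_2\lesssim\rho\mu\eta$. Along a Reeb segment of length $1/\mu$, the function $h$ varies by $O(\rho/\lambda)$. It follows that $(1-A_\mu)u'$, and so also $(1-A_\mu)u$, has norm $\lesssim\eta$ in $L^2(|h|\ge c\rho)$. Finally,
\[
\|[f(S),A_\mu]b'\|\lesssim R\mu^{-\beta}C_\mu\lesssim\eta .
\]
This proves \eqref{eq:claim}.

Now put $\mu_j=2^{-j}\lambda^2$, $b_0=b$ and $b_{j+1}=A_{\mu_j}b_j$. Let $J$ be the largest integer with $\mu_J\ge\min\{\mu_*,\lambda^2\}$. For $j\le J$ the $b_j$ are $\mu_j$-bumps, uniformly in $j$, and
\[
b=\sum_{j<J}(1-A_{\mu_j})b_j+b_J .
\]
By \eqref{eq:bump}, the term $b_J$ and the terms with $\rho\mu_j<\mu_*$ together contribute $\lesssim C_{\mu_*/\rho}$. There are $O(\log(2+\lambda\rho))=O(\log 2R)$ other terms. As $\beta\ge1/2$, each of them contributes $\lesssim C_{\mu_*/\rho}$, by \eqref{eq:claim}.
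\end{proof}

\begin{prop}\label{prop:l1}
For every $\varepsilon>0$ there is a $j_0$ such that, if $R\ge1$, $\supp F\subseteq[1/4,4]$ and $\|F^{(j)}\|_2\le R^j$ for $j\le j_0$, then
\[
\sup_{\lambda>0}\|F(L/\lambda^2)\|_{1\to1}\lesssim R^{\nu/2+\varepsilon}.
\]
\end{prop}

\begin{proof}
For bounded $\lambda$ only finitely many eigenfunctions are involved, and $\|F\|_\infty\lesssim R^{1/2}$. So let $\lambda$ be large. Let $b_y\ge0$ be a $\lambda^2$-bump at $y$ with integral $1$, supported in the $\varrho$-ball of radius $c/\lambda$. If $c$ is small, then \eqref{eq:holder} gives
\[
\|\Ker_{F(L/\lambda^2)}(\cdot,y)-F(L/\lambda^2)b_y\|_1\le\tfrac12\|F(L/\lambda^2)\|_{1\to1}.
\]
The right-hand side is finite, so it suffices to bound the $L^1$ norm of $u=F(L/\lambda^2)b_y$.

Let $t_*=\min\{1,R^\varepsilon t\}$. By \eqref{eq:crude} with $N$ large, $u$ has $L^1$ norm $O(1)$ outside a $\varrho$-ball of radius $O(t_*)$ about $y$. The part of this ball where $\dist(\cdot,y)\simeq\rho$ has measure $O(\rho^{2n}t_*^2)$. We apply the Cauchy--Schwarz inequality and Proposition \ref{prop:wp}, and sum over dyadic $\rho\lesssim t_*$. This gives
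\[
\|u\|_1^2\lesssim1+R^{C\varepsilon}\lambda^{2n}(1+t)(\lambda+R^{1/\beta})\min\{1,t\}^{2n+1}.
\]
Apart from the factor $R^{C\varepsilon}$, the last term is $\lesssim R^{2n}(R+tR^{1/\beta})$ for $t\le1$, and $\lesssim\lambda^{2n}tR^{1/\beta}$ for $t\ge1$. Both quantities are $O(R^\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F\in L^2_s$ be supported in $[1/2,2]$. A Littlewood--Paley decomposition gives $F=\sum_{R\in2^{\mathbb N}}F_R$, with $\supp F_R\subseteq[1/4,4]$ and $\|F_R^{(j)}\|_2\lesssim_jR^{j-s}\|F\|_{L^2_s}$. For the kernel of $F_R(L/\lambda^2)$ we use Proposition \ref{prop:l1} where $\lambda\varrho\le R^2$, and \eqref{eq:crude} elsewhere. For small $\varepsilon>0$ we obtain
\begin{equation}\label{eq:single}
\sup_{y,\lambda}\int|\Ker_{F(L/\lambda^2)}(p,y)|\,(1+\lambda\varrho(p,y))^\varepsilon\,dm(p)\lesssim\|F\|_{L^2_s}.
\end{equation}
Together with \eqref{eq:crude}, this proves the assertion on Bochner--Riesz means, because $(1-t)_+^\kappa$ is locally in $L^2_s$ for $s<\kappa+1/2$.

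A general $F$ with $\|F\|_{(s)}\le1$ is, away from $0$, a sum of pieces supported in $[\lambda^2/2,2\lambda^2]$, $\lambda^2\in2^{\mathbb Z}$. By \eqref{eq:single} and \eqref{eq:holder}, their kernels $\Ker_\lambda$ satisfy, with $\rho=\varrho(y,y')$,
\[
\int_{\varrho(p,y)>2\rho}|\Ker_\lambda(p,y)-\Ker_\lambda(p,y')|\,dm(p)\lesssim\min\{(\lambda\rho)^\gamma,(\lambda\rho)^{-\varepsilon}\}.
\]
This is summable in $\lambda$, and Calder\'on--Zygmund theory on the doubling space $(M,\varrho,m)$ completes the proof.
\end{proof}

\section{Resonant perturbations of the Heisenberg sub-Laplacian}\label{s:beams}

From now on $\beta<1$ and a small $\delta>0$ are fixed, and $\lambda\to\infty$. We use the parameters
\[
D=\lambda^\delta,\qquad K=D^{c_0},\qquad Y=K^{C_0},\qquad T=\lambda K^3Y^2 .
\]
We write $A\lessapprox B$ if $A\lesssim K^CB$ with $C$ independent of $c_0$ and $C_0$. In particular $\log\lambda\lessapprox1$. We first choose $C_0$ larger than the finitely many exponents $C$ that occur. We then choose $c_0>0$ so small that every product of powers of $K$ and $Y$ that occurs is at most $D^{1/200}$.

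Let $L_0=-\sum X_j^2$ and $\Res=(L_0-1-i/T)^{-1}$. Unlabelled norms are now $L^2$ norms. A function is called \emph{negligible} if it is a sum $e_1+e_2$ with
\[
\|e_1\|=o(T^{-1/2}),\qquad\|\Res e_2\|\lesssim D^{-1/100}T^{1/2}.
\]

\subsection{Radial waves}
We consider functions of $\rho=|x|$ and $z$. We identify them unitarily with elements of $L^2(d\rho\,dz)$, through multiplication by a constant times $\rho^{n-1/2}$. At frequency $\zeta\ne0$ in $z$, the operator $L_0$ acts as $-\Delta_x+\zeta^2|x|^2/4$. Its radial eigenvalues are $v_k|\zeta|$, where $v_k=2k+n$ and $k\in\mathbb N$.

The normalised real eigenfunctions $\Phi_{k,\zeta}(x)$ are Laguerre functions \cite{Th}, with
\[
\Phi_{k,\zeta}(0)=(|\zeta|/2\pi)^{n/2}\tbinom{k+n-1}{k}^{1/2}.
\]
Let $\varphi_{k,\zeta}(\rho)$ be the corresponding elements of $L^2(d\rho)$, and set
\[
\zeta_k=1/v_k,\qquad\varphi_k=\varphi_{k,\zeta_k},\qquad E_k=\varphi_k(\rho)e^{i\zeta_kz}.
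\]
Thus $L_0E_k=E_k$. The eigenvalue equation, scaling and the Laguerre recurrences give, for $k\ge1$ and $|\xi|\le\zeta_k/2$,
\begin{equation}\label{eq:lag}
\|\rho\varphi_k\|\lesssim k,\qquad\|\varphi_k'\|_{L^2(1,\infty)}\lesssim1,\qquad\|\varphi_{k,\zeta_k+\xi}-\varphi_k\|\lesssim k^2|\xi| .
\end{equation}
Furthermore, with $p_k(\rho)=(1-\zeta_k^2\rho^2/4)^{1/2}$ and a suitable primitive $S_k$ of $p_k$,
\begin{equation}\label{eq:wkb}
\varphi_k=a_kp_k^{-1/2}(\cos S_k+O(1/\rho))\quad\text{for }1\le\rho\le2k,\qquad a_k\simeq k^{-1/2}.
\end{equation}
This is the Liouville--Green approximation \cite[Chapter 6, Theorem 2.2]{Ol} for the equation $\varphi_k''+(p_k^2-c_n\rho^{-2})\varphi_k=0$, whose error control function has variation $O(1/\rho)$ on $[\rho,2k]$. The amplitude $a_k$ is comparable to the Cauchy data at $\rho=1$, and hence to $\Phi_{k,\zeta_k}(0)$.

Let $D\le r\le T/D$. Sums in $k$ will run over $[r,2r]$, where the $\zeta_k$ are $r^{-2}/13$-separated. The large sieve inequality \cite{Mon} gives, for vectors $h_k$ in a Hilbert space and intervals $J$ with $|J|\ge r^2$,
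\begin{equation}\label{eq:sieve}
\int_J\Big\|\sum h_ke^{i\zeta_kz}\Big\|^2dz\lesssim|J|\sum\|h_k\|^2 .
\end{equation}

Put $\Xi=D^{-1/2}r^{-2}$, and fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For an amplitude $\alpha=\alpha(z)$ define the wave packet
\[
\WP_k\alpha=\frac1{2\pi}\int\hat\alpha(\xi)\chi(\xi/\Xi)\,\varphi_{k,\zeta_k+\xi}(\rho)\,e^{i(\zeta_k+\xi)z}\,d\xi .
\]
It satisfies exactly
\begin{equation}\label{eq:transport}
(L_0-1)\WP_k\alpha=-iv_k\WP_k\alpha' .
\end{equation}

\begin{lm}\label{lm:packet}
Let $|\alpha|_r=D^{-1/2}\|\alpha\|+D^{1/2}r^2\|\alpha'\|$. For scalars $d_k$, and functions $h_k\in L^2(d\rho)$ orthogonal to $\varphi_k$,
\begin{align*}
\Big\|\sum d_k(\WP_k\alpha-\alpha E_k)\Big\|&\lesssim|\alpha|_r\Big(\sum|d_k|^2\Big)^{1/2},\\
\Big\|\Res\Big(\alpha\sum h_ke^{i\zeta_kz}\Big)\Big\|&\lesssim T|\alpha|_r\Big(\sum\|h_k\|^2\Big)^{1/2}.
\end{align*}
\end{lm}

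\begin{proof}
Let $\tilde\alpha$ have Fourier transform $\hat\alpha\,\chi(\cdot/\Xi)$, and partition $\RR$ into intervals $J$ of length $r^2$. Then
\[
r^2\sum_J\sup_J|\alpha-\tilde\alpha|^2\lesssim\|\alpha-\tilde\alpha\|^2+r^4\|\alpha'\|^2\lesssim\Xi^{-2}\|\alpha'\|^2 .
\]
By \eqref{eq:sieve} and $\|\Res\|\le T$, we may therefore replace the factors $\alpha$ by $\tilde\alpha$. The summands then have disjoint frequency supports in $z$, and the first bound follows from \eqref{eq:lag}.

For the second, let $|\zeta-\zeta_k|\le\Xi$. The component of $h_k$ along $\varphi_{k,\zeta}$ is $O(D^{-1/2}\|h_k\|)$. On the other components $\Res$ is $O(r)=O(T/D)$, because $|v_j\zeta-1|\gtrsim1/r$ for $j\ne k$.
\end{proof}

\subsection{Beams and resonances}
A unit vector $c=(c_k)_{r\le k\le2r}$ in $\ell^2$ is \emph{admissible} if either $|c_k|\lesssim r^{-1/2}$ for all $k$, or only one $c_k$ is nonzero. We associate with it a \emph{beam} $\psi$ of radius $r$ and its companion $\psi^*$:
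\[
\psi=\sum c_kv_k^{-1/2}E_k,\qquad\psi^*=\sum c_kv_k^{1/2}E_k .
\]
Let $w(\rho)=w_0(\rho/r)$, with a fixed nonzero $w_0\ge0$ in $C_c^\infty(1,2)$. By \eqref{eq:wkb}, $\gamma_k:=\int w\varphi_k^2\simeq1$. Put
\[
\Psi=w\sum c_kv_k^{1/2}\gamma_k^{-1}E_k .
\]
We write $\|G\|_*$ for the supremum of the root mean squares of $G$ over the boxes $[r,2r]\times J$ with $|J|=r^2$. By \eqref{eq:sieve} and \eqref{eq:lag}, this quantity is $O(1)$ for each of $r\psi$, $r^2\partial_z\psi$, $\Psi$, $\partial_\rho\Psi$ and $r\partial_z\Psi$.

\begin{lm}\label{lm:trunc}
There is a smooth function $\Psi_Y$, supported in $r<\rho<2r$, such that
\[
|\Psi_Y|\le Y,\qquad|\partial_\rho\Psi_Y|+r|\partial_z\Psi_Y|\lesssim Y^2,\qquad\|\Psi-\Psi_Y\|_*\lessapprox1/Y .
\]
\end{lm}

\begin{proof}
It suffices to show that the mean of $|\Psi|^4$ on each box is $O(\log^2r)$. Indeed, we can then mollify $\Psi\ind_{|\Psi|\le Y}$ at scale $1/Y$ in $\rho$ and $r/Y$ in $z$.

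If only one $c_k$ is nonzero, then $\Psi$ is bounded. Otherwise we use the classical fourth moment argument (cf.\ \cite{Ho}). By \eqref{eq:wkb}, up to an error $O(r^{-1/2})$, $\Psi$ is the sum of two expressions
\[
r^{-1/2}\sum w_k(\rho/r)\,e^{\pm iS_k(\rho)+i\zeta_kz},
\]
with $w_k$ bounded in $C_c^\infty(1,2)$. Majorise $\ind_J$ by a function of integral $O(r^2)$ with Fourier support in $[-r^{-2},r^{-2}]$, and expand the fourth power. Only quadruples with
\[
|\zeta_{k_1}+\zeta_{k_2}-\zeta_{k_3}-\zeta_{k_4}|\le r^{-2}
\]
survive, so $k_1,k_3,k_4$ leave $O(1)$ choices for $k_2$.

Now $p_k(\rho)=P(\rho\zeta_k)$, where $P(t)=(1-t^2/4)^{1/2}$ has $-P''\simeq1$ on the relevant range. Also
\[
P(t)+P(t+t_1+t_2)-P(t+t_1)-P(t+t_2)=t_1t_2\iint_{[0,1]^2}P''(t+\sigma_1t_1+\sigma_2t_2)\,d\sigma .
\]
Put $q=|k_3-k_1||k_4-k_1|/r$, and regard $S_{k_1}+S_{k_2}-S_{k_3}-S_{k_4}$ as a function of $\rho/r$. By the last identity, its first derivative has size $\simeq q$, up to an error $O(1)$, and its second derivative is $O(1+q)$. One integration by parts bounds the mean in $\rho$ by $O(1/(1+q))$. The fourth moment is thus
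\[
\lesssim r^{-2}\sum_{k_1,k_3,k_4}(1+q)^{-1}\lesssim\log^2r .\qedhere
\]
\end{proof}

A frequency $\zeta$ is \emph{resonant} if $|v_k|\zeta|-1|\le D^{1/2}/T$ for some $k\in\mathbb N$. At all other frequencies $\Res$ has norm at most $D^{-1/2}T$. Let $B=D^{1/24}$.

\begin{lm}\label{lm:count}
Assume that $Kr\le T/D$. Let $j\in\{-1,1,2\}$ and $r^{-2}/30\le|\xi|\le B/r$. Then $\xi+j\zeta_l$ is resonant for only $O(Kr/B)$ integers $l\in[Kr,2Kr]$.
\end{lm}

\begin{proof}
The inequality $|\xi v_l+j|\le1/B$ forces $|\xi|\gtrsim1/(Kr)$, so it holds for $O(Kr/B)$ values of $l$. The other values form at most two intervals, on which $B^{-1}\le|\xi v_l+j|\lesssim B^2$. There the function
\[
f(l)=\frac1{\xi+j\zeta_l}=\frac{2l+n}{\xi(2l+n)+j}
\]
satisfies $|f|\lesssim BKr$ and $B^{-6}|\xi|\lesssim|f''|\lesssim B^3|\xi|$. At a resonance, the distance of $f(l)$ from $\mathbb Z$ is at most $|f(l)|D^{1/2}/T\lesssim B^{-11}$.

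Van der Corput's test \cite[Theorem 2.2]{GK} bounds an exponential sum of length $N$, whose phase has second derivative between $\Lambda$ and $A\Lambda$ in modulus, by $O(AN\Lambda^{1/2}+\Lambda^{-1/2})$. For $1\le h\le B^8$ this gives
\[
\Big|\sum_le^{2\pi ihf(l)}\Big|\lesssim KrB^6(B^9/r)^{1/2}+B^3rh^{-1/2}\le Kr/B+B^3rh^{-1/2},
\]
as $r\ge B^{24}$. By the Fej\'er kernel of order $\lfloor B^8\rfloor$, the number of resonances is at most a constant times $KrB^{-8}$ plus the mean of these sums over $h$. This is $O(Kr/B)$.
\end{proof}

\subsection{Conversion of a beam}
Let $z_r=rT/K$ and $\vartheta_r(z)=\vartheta(z/z_r)$. Here $\vartheta$ is a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $\pi/2$ on $[2,\infty)$.

\begin{prop}\label{prop:conv}
Let $D\le r\le T/(DK)$, and let $\psi$ be a beam of radius $r$. Then there exist an integer $l\in[Kr,2Kr]$ and a smooth real function $V$, supported in $[r,2r]\times[z_r,2z_r]$, with
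\begin{equation}\label{eq:V}
|V|+|\partial_\rho V|+r|\partial_zV|\lesssim K^2Y^2/T,
\end{equation}
such that, for the beam $\tilde\psi=v_l^{-1/2}E_l$, the function
\[
V(\psi\cos\vartheta_r+\tilde\psi\sin\vartheta_r)-i\vartheta_r'\,(\psi^*\sin\vartheta_r-\tilde\psi^*\cos\vartheta_r)
\]
is negligible.
\end{prop}

\begin{proof}
For $l\in[Kr,2Kr]$, to be chosen at the end, define on $[r,2r]$
\[
\Theta=2a_l^{-1}(v_lp_l)^{1/2}\cos S_l,\qquad\Theta_2=v_l^{-1/2}\Theta\varphi_l=1+\cos2S_l+O(1/r).
\]
Set
\[
V=V_++\overline{V_+},\qquad V_+=i\vartheta_r'\,\Theta\,e^{-i\zeta_lz}\,\Psi_Y .
\]
Since $|\Theta|+|\Theta'|\lesssim Kr$, the bound \eqref{eq:V} holds.

Let $\Gamma=w\sum|c_k|^2\gamma_k^{-1}\varphi_k^2$, which is the mean of $\bar\Psi\psi$ in $z$. Put
\[
G_1=r(\bar\Psi_Y\psi-\Gamma),\qquad G_{-1}=r\Psi_Y\psi,\qquad G_2=\bar\Psi_Y,\qquad\Theta_{\pm1}=\Theta/r .
\]
The four products to be considered are
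\begin{align*}
V_+\tilde\psi&=i\vartheta_r'\,\Theta_2\Psi_Y,&
\overline{V_+}\psi&=-i\vartheta_r'\,e^{i\zeta_lz}(\Theta\Gamma+\Theta_1G_1),\\
V_+\psi&=i\vartheta_r'\,e^{-i\zeta_lz}\Theta_{-1}G_{-1},&
\overline{V_+}\tilde\psi&=-i\vartheta_r'\,e^{2i\zeta_lz}\Theta_2G_2 .
\end{align*}
Below, $\alpha$ stands for $\vartheta_r'\sin\vartheta_r$ or $\vartheta_r'\cos\vartheta_r$. As $r^2/z_r\le1/D$, we have
\begin{equation}\label{eq:alpha}
\|\alpha G\|\lessapprox T^{-1/2}\|G\|_*,\qquad r^{1/2}(|\alpha|_r+|\alpha|_{Kr})\lessapprox(DT)^{-1/2},
\end{equation}
for any $G$ supported in $r\le\rho\le2r$.

\emph{Main terms.} By \eqref{eq:alpha} and Lemma \ref{lm:trunc}, we may replace $\Psi_Y$ by $\Psi$ in $V_+\tilde\psi$. We have
\[
\Theta_2\Psi=\sum c_kv_k^{1/2}h_ke^{i\zeta_kz},\qquad h_k=\gamma_k^{-1}\Theta_2w\varphi_k,\qquad\|h_k\|\lesssim1 .
\]
On $[r,2r]$ both $p_l$ and $p_l-p_k$ are $\gtrsim1$. So \eqref{eq:wkb} and an integration by parts give $\int w\varphi_k^2\cos2S_l=O(1/r)$. Therefore
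\begin{align*}
\langle h_k,\varphi_k\rangle&=1+O(1/r),\\
\langle\Theta\Gamma,\varphi_l\rangle&=v_l^{1/2}\sum|c_k|^2\langle h_k,\varphi_k\rangle=v_l^{1/2}(1+O(1/r)).
\end{align*}
Also $\|\Theta\Gamma\|\lessapprox r^{1/2}$. We discard the components orthogonal to $\varphi_k$ and to $\varphi_l$ by Lemma \ref{lm:packet} and \eqref{eq:alpha}. It follows that $\alpha(\Theta_2\Psi-\psi^*)$ and $\alpha(e^{i\zeta_lz}\Theta\Gamma-\tilde\psi^*)$ are negligible. This produces the two terms in the statement.

It remains to make $\Theta_je^{ij\zeta_lz}\alpha G_j$ negligible for $j=-1,1,2$. Here $\Theta_j$ depends only on $\rho$, and $|\Theta_j|\lessapprox1$. The function $G_j$ \emph{does not depend on $l$}, and $\|G_j\|_*+r\|\partial_zG_j\|_*\lesssim Y^2$. We split $\alpha G_j$ according to its frequency $\xi$ in $z$.

\emph{Low frequencies.} Let $\Pi$ be a smooth Fourier cutoff in $z$ at scale $r^{-2}$, equal to $1$ for $|\xi|\le r^{-2}/30$ and supported in $|\xi|<r^{-2}/13$. If $\Psi_Y$ is replaced by $\Psi$ in the definition of $G_j$, the result is annihilated by $\Pi$. Moreover, for each fixed $\rho\in[r,2r]$, the mean of $|r\psi|^2$ over a $z$-interval of length $r^2$ is $O(1)$, by \eqref{eq:sieve} and \eqref{eq:wkb}. The Cauchy--Schwarz inequality in the convolution defining $\Pi$ thus gives
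\[
\|\Pi G_j\|_*\lesssim\|\Psi-\Psi_Y\|_*\lessapprox1/Y .
\]
The commutator of $\Pi$ with $\alpha$ gains a factor $r^2/z_r\le1/D$. Hence
\[
\|\Pi(\alpha G_j)\|\lessapprox(1/Y+Y^2/D)\,T^{-1/2},
\]
and this part is negligible.

\emph{High frequencies.} By the bound on $\partial_zG_j$, the part with $|\xi|>B/r$ has norm $\lessapprox Y^2B^{-1}T^{-1/2}$. It is negligible too.

\emph{Intermediate frequencies.} What is left has frequencies in the range of Lemma \ref{lm:count}. By Plancherel's theorem and averaging over $l$, we can choose $l$ so that, for all three $j$, the part where $\xi+j\zeta_l$ is resonant has norm $\lessapprox Y^2B^{-1/2}T^{-1/2}$. The nonresonant part contributes a function $e$ with $\|\Res e\|\lessapprox Y^2D^{-1/2}T^{1/2}$. Both are negligible.
\end{proof}

\section{Sharpness of the threshold}\label{s:sharp}

We now feed a localised source into a chain of conversions.

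\begin{prop}\label{prop:res}
Let $\mathcal O$ be a neighbourhood of the origin in a Darboux chart. For large $\lambda$ there are real functions $V_\lambda\in C_c^\infty(\mathcal O)$, with $\|V_\lambda\|_{\Lambda_\beta}\to0$ as $\lambda\to\infty$, that have the following property. If a structure on $M$ has $a_{ij}=\delta_{ij}$ and $m=1+V_\lambda$ in $\mathcal O$, then, for $1\le p\le2$,
\[
\|(L/\lambda^2-1-i/T)^{-1}\|_{p\to p}\gtrsim\lambda^{(\nu+1)/2-Q\delta-Q(1-1/p)} .
\]
The constant does not depend on $\lambda$, on $p$, or on the structure outside $\mathcal O$.
\end{prop}

\begin{proof}
Let $r_0=D\lambda^{2-1/\beta}$ and $r_j=K^jr_0$, and let $N$ be the largest integer with $r_N\le\lambda/D$. Since $\beta<1$ and $\delta$ is small, $N\ge1$. Also $N$ is bounded independently of $\lambda$, and $r_N\ge\lambda/D^2$.

\emph{The source.} Fix nonnegative cutoffs $0\ne\chi_1\in C_c^\infty(3/10,2/5)$ and $\chi_2\in C_c^\infty(1/2,2)$, with $\chi_2(1)=1$. The convolution kernel of $\chi_2(L_0)$ is a Schwartz function \cite{Hu}. Let $f$ be the result of applying $r_0^{1/2}\chi_1(-ir_0Z)$ to it. Then $\|f\|_{L^p(\HH^n)}\lesssim r_0^{1/2}$ for all $p$.

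At frequency $\zeta$, the coefficient of $f$ along $\varphi_{k,\zeta}$ is
\[
f_k(\zeta)=r_0^{1/2}\chi_1(r_0\zeta)\,\chi_2(v_k\zeta)\,\Phi_{k,\zeta}(0).
\]
It vanishes unless $k\simeq r_0$, and $|f_k|+r_0^{-1}|f_k'|\lesssim1$. After multiplying $f$ by a constant $\simeq1$, the vector $c_k=iv_k^{-1/2}f_k(\zeta_k)$ is admissible. Let $\psi_0$ be its beam, which has radius $r_0$.

Let $\Xi=D^{-1/2}r_0^{-2}$ and $\alpha_0(z)=\sin\vartheta(\Xi z)$. The coefficients of
\begin{equation}\label{eq:source}
f+i\sum c_kv_k^{1/2}\WP_k\alpha_0'
\end{equation}
at $\zeta=\zeta_k+\xi$ are $O(\min\{1,|\xi|/\Xi\})$. There $\Res$ is bounded by $1/|v_k\xi|$. So $\Res$ applied to \eqref{eq:source} has squared norm $O(1/(r_0\Xi))=O(D^{-1/2}T)$, and \eqref{eq:source} is negligible.

\emph{The perturbation.} Starting from $\psi_0$, Proposition \ref{prop:conv} successively gives beams $\psi_1,\dots,\psi_N$ of radii $r_1,\dots,r_N$, together with $N$ perturbations with disjoint supports. Let $V$ be their sum. By \eqref{eq:V},
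\[
|V|+|\nabla V|+r_0|ZV|\lesssim1/(\lambda K).
\]
The function $V_\lambda=V\circ\delta_\lambda$ is supported in $\mathcal O$, because $r_N\le\lambda/D$ and $r_NT\le\lambda^2D^{-1/2}$. Its horizontal gradient is $O(1/K)$. Its $\beta$-H\"older constant along $Z$ is $O((\lambda^2/r_0)^\beta/(\lambda K))=O(1/K)$. So $\|V_\lambda\|_{\Lambda_\beta}\to0$.

\emph{An approximate solution.} Let $l$ be the level of the last beam, so that $\psi_N=v_l^{-1/2}E_l$. Define the amplitudes
\begin{gather*}
A_0=\alpha_0\cos\vartheta_{r_0},\qquad A_j=\sin\vartheta_{r_{j-1}}\cos\vartheta_{r_j}\quad(0<j<N),\\
A_N(z)=\sin\vartheta_{r_{N-1}}(z)\,\exp\Big(-\frac1{v_lT}\int_0^z\sin\vartheta_{r_N}\Big).
\end{gather*}
Let $u^\flat=\sum A_j\psi_j$. Let $u$ be obtained from $u^\flat$ by replacing each $A_jE_k$ with the wave packet $\WP_kA_j$, defined with $r=r_j$. Lemma \ref{lm:packet} gives
\[
\|u-u^\flat\|\lesssim D^{-1/4}T^{1/2},\qquad\|u\|\lesssim T^{1/2}.
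\]

We compute $(L_0-1-i/T)u$ by \eqref{eq:transport}. There are three kinds of terms.
\begin{itemize}
\item The derivative of $\alpha_0$ gives $f$, up to the negligible function \eqref{eq:source}.
\item For $j<N$, the derivatives of $\cos\vartheta_{r_j}$ and $\sin\vartheta_{r_j}$ give
\[
i\vartheta_{r_j}'(\psi_j^*\sin\vartheta_{r_j}-\psi_{j+1}^*\cos\vartheta_{r_j}),
\]
up to an error that is negligible by Lemma \ref{lm:packet} and \eqref{eq:alpha}. By Proposition \ref{prop:conv}, these terms add up to $Vu^\flat$ plus a negligible function.
\item The derivative of the exponential cancels $-iA_N/T$ for $z\ge2z_{r_N}$. What remains of $-iu/T$ consists, for each $j\le N$, of packets with amplitude $O(1/T)$ supported in $[0,2z_{r_j}]$. Their norm is $O(T^{-1}(z_{r_j}/r_j)^{1/2})=O((KT)^{-1/2})$.
\end{itemize}
The function $Vu^\flat-(1+i/T)Vu$ is negligible as well. Setting $P=L_0-(1+i/T)(1+V)$, we conclude that $Pu=f+e_1+e_2$, with $e_1,e_2$ as in the definition of negligibility. Hence $\tilde u=u-\Res e_2$ satisfies, by \eqref{eq:V},
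\[
\|P\tilde u-f\|=o(T^{-1/2}),\qquad\|\tilde u-u^\flat\|\lesssim D^{-1/100}T^{1/2}.
\]

\emph{Transfer to $M$.} Let $\chi_\lambda=\chi_0\circ\delta_{1/\lambda}$, where $\chi_0\in C_c^\infty(\mathcal O)$ equals $1$ near $0$. By \eqref{eq:lag} and \eqref{eq:sieve}, $\|\rho u^\flat\|\lesssim r_NT^{1/2}$. Moreover $u^\flat$ decays exponentially in $z$ at scale $r_NT$. So $\tilde u$ has norm $O(D^{-1/100}T^{1/2})$ on $\{\chi_\lambda\ne1\}$, and
\[
\|[L_0,\chi_\lambda]\tilde u\|_{W^{-1}}\lesssim\lambda^{-1}D^{-1/100}T^{1/2}=o(T^{-1/2}).
\]
Thus $P(\chi_\lambda\tilde u)-\chi_\lambda f$ is a sum of functions, and of horizontal derivatives of functions, that are supported in $\delta_\lambda\mathcal O$ and have $L^2$ norm $o(T^{-1/2})$.

We identify $\mathcal O$ with $\delta_\lambda\mathcal O$ and rescale the measure on $M$ accordingly. Then $L/\lambda^2-1-i/T$ becomes $(1+V)^{-1}P$ on $\mathcal O$. By the spectral theorem, its inverse on $M$ maps the dual of $\mathcal H$ to $L^2$ with norm $O(T)$. Therefore
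\[
U:=(L/\lambda^2-1-i/T)^{-1}\frac{\chi_\lambda f}{1+V}
\]
differs from $\chi_\lambda u^\flat$ by $o(T^{1/2})$ in $L^2$.

Let $\Omega=\{r_N\le|x|\le2r_N,\ r_NT\le z\le2r_NT\}\subseteq\HH^n$. On $\Omega$ we have $\chi_\lambda=1$ and $u^\flat=A_N\psi_N$, with $A_N\simeq1$. Regarding $u^\flat$ as a function on $\HH^n$, we get from \eqref{eq:wkb}
\[
\|u^\flat\|^2_{L^2(\Omega)}\simeq T,\qquad\sup_\Omega|u^\flat|^2\lesssim T/|\Omega|,\qquad|\Omega|\simeq r_N^{2n+1}T\le\lambda^Q .
\]
Pairing $U$ with $u^\flat\ind_\Omega$ gives $\|U\|_{L^1(\Omega)}\gtrsim(T|\Omega|)^{1/2}$. By H\"older's inequality, the norm of the resolvent on $L^p$ is at least a constant times
\[
Tr_N^{n+1/2}r_0^{-1/2}\lambda^{-Q(1-1/p)}\ge\lambda^{(\nu+1)/2-Q\delta-Q(1-1/p)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Start from a smooth structure that has $a_{ij}=\delta_{ij}$ and $m=1$ in a Darboux chart. In this chart choose disjoint balls $\mathcal O_j$ shrinking to a point. After a left translation, apply Proposition \ref{prop:res} to $\mathcal O_j$, with $\delta=\delta_j\to0$. Choose $\lambda_j$ so large that $\|V_{\lambda_j}\|_{\Lambda_\beta}\le2^{-j-1}$, and that the constant in the proposition exceeds $\lambda_j^{-\delta_j}$.

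Keep $a$, and set $m=1+\sum_jV_{\lambda_j}$. This is a structure of class $\Lambda_\beta$, smooth outside one point. Since $\lambda_j\le T_j\le\lambda_j^{1+\delta_j}$, the multipliers $F_j(t)=(t/\lambda_j^2-1-i/T_j)^{-1}$ satisfy
\[
\|F_j(L)\|_{p\to p}\ge T_j^{(\nu+1)/2-Q(1-1/p)-o(1)},\qquad\|F_j\|_{(s)}\lesssim T_j^{s+1/2}.
\]
So \eqref{eq:mh} requires $s\ge\nu/2-Q(1-1/p)$. A weak type estimate with $1/2<s<\nu/2$ would contradict this by interpolation.

Finally, for $\kappa\ge0$,
\[
(t-1-i/T)^{-1}=(\kappa+1)\int_0^\infty(1-t/\sigma)_+^\kappa\,\frac{\sigma^\kappa\,d\sigma}{(\sigma-1-i/T)^{\kappa+2}} .
\]
Uniform $L^1$ bounds for the Bochner--Riesz means of order $\kappa$ thus imply $\|F_j(L)\|_{1\to1}\lesssim T_j^{\kappa+1}$. This forces $\kappa\ge(\nu-1)/2$.
\end{proof}

\end{document}
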